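\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{\textbf{Instability and nonuniqueness of steady compressible Navier-Stokes solutions in a finite channel with noncharacteristic boundary conditions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the isentropic compressible Navier-Stokes equations in a two-dimensional channel of finite length, with constant inflow and outflow data. In one dimension the steady solution is unique, and numerical studies have found it stable at every amplitude tested. We prove that both properties fail in two dimensions, for every $\gamma$-law, every ratio of viscosities and every channel width. For data near a standing shock satisfying an explicit strength condition, and for small viscosity $\nu$, the planar solution has at least $c/\nu$ growing modes, with growth rates bounded below independently of $\nu$. It is also nonlinearly unstable. We show that nonplanar time-periodic solutions bifurcate from it, and deduce that classical steady solutions with constant oblique data are not unique. The instability is an exchange of vorticity and sound between the shock and the outlet. The proofs use no spectral hypothesis and no numerical computation.
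\end{abstract}

\section{Introduction}

Melinand and Zumbrun \cite{MZ} showed that the isentropic Navier-Stokes equations on an interval, with inflow at one end and outflow at the other, have exactly one steady solution for each choice of data. They reduced its nonlinear stability to a spectral condition, which held in all of their computations. Among the open problems they listed are large-amplitude uniqueness and stability for the multi-D version of this ``shock tube'', and its behavior at small viscosity.

We show that uniqueness and stability are both lost as soon as there is a transverse variable. If the tube contains a sufficiently strong shock, the planar flow is unstable, and the number of growing modes is at least proportional to the Reynolds number. Constant normal data can then sustain time-periodic flows. If a suitable constant tangential velocity is added to the data, these become steady flows different from the planar one.

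\subsection{Setting}

Let $\Omega=(0,1)\times(\mathbb R/W\mathbb Z)$, with coordinates $(x,y)$ and any width $W>0$. The density $\rho$ and velocity $\bu=(u,v)$ satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\rho_t+\dv(\rho\bu)=0,\\
&\rho(\bu_t+\bu\cdot\nabla\bu)+\nabla P(\rho)=\nu\mathcal A\bu,\qquad \mathcal A=\mu\Delta+(1-\mu)\nabla\dv,
\end{aligned}\right.
\end{equation}
where $\nu>0$ and $0<\mu\le1$. The boundary conditions are
\begin{equation}\label{BC}
(\rho,u,v)|_{x=0}=(\rho_0,u_0,0),\qquad (u,v)|_{x=1}=(u_1,0),
\end{equation}
with positive constants $\rho_0,u_0,u_1$. Solutions independent of $y$ with $v=0$ are those of \cite{MZ}. We take $P$ real analytic on $(0,\infty)$ and the inflow supersonic:
\[
P'>0,\qquad P''\ge0,\qquad u_0^2>P'(\rho_0).
\]
This includes $P=A\rho^\gamma$ for all $\gamma\ge1$.

The momentum flux $g(u)=\rho_0u_0u+P(\rho_0u_0/u)$ has $g''>0$, tends to $+\infty$ as $u\to0$, and has $g'(u_0)>0$. So there is a unique $u_+<u_0$ with $g(u_+)=g(u_0)$. Together with $\rho_+=\rho_0u_0/u_+$, it is the state behind a standing shock. Let $c_+^2=P'(\rho_+)$. We choose units of density and time in which $\rho_+=c_+=1$; this multiplies $\nu$ by a constant. Set
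\begin{equation}\label{Mbeta}
M=u_+=\rho_0u_0\in(0,1),\qquad \beta=u_0u_+=\frac{P(1)-P(\rho_0)}{1-\rho_0}\in(M^2,1].
\end{equation}
For $\omega>\omega_c:=\sqrt{1-M^2}$, define the positive quantities
\begin{equation}\label{ab}
\begin{gathered}
k(\omega)=\sqrt{\omega^2-\omega_c^2},\qquad a(\omega)=(1+M^2)\omega^2+2M^2-(1-M^2)\beta,\\
b(\omega)=M\Big[\frac k\omega(\omega^2+\beta)+\frac\omega k(\omega^2+2M^2-\beta)\Big],\qquad R=(1-M^2)(\beta-M^2).
\end{gathered}
\end{equation}
Our condition on the strength of the shock is
\begin{equation}\label{S}\tag{S}
\min\{a(\omega),b(\omega)\}<R\quad\text{for some }\omega>\omega_c.
\end{equation}
It does not involve $\nu$, $\mu$ or $W$.

Section \ref{s:steady} describes the planar steady states. Section \ref{s:linear} computes their Evans function at small viscosity. Spectral instability (Theorem \ref{t:spec}) and nonlinear instability (Theorem \ref{t:nonlin}) are proved in Sections \ref{s:spec} and \ref{s:nonlin}. Section \ref{s:bif} constructs the nonplanar solutions (Theorem \ref{t:bif}). Theorems \ref{t:spec} and \ref{t:bif} are the main results.

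\begin{remark}
Condition \eqref{S} holds whenever $u_0\ge4c_+$. Indeed, then $M\le1/4$, and at $\omega^2=\frac43(1-M^2)$,
\[
b/M=\tfrac{10}3+\tfrac23M^2-\tfrac32\beta<\tfrac{10}3<\tfrac{225}{64}\le(1-M^2)(u_0-M)=R/M.
\]
For a $\gamma$-law and compression ratio $\kappa=u_0/u_+$, we have $\beta\ge1/\gamma$, $u_0^2=\beta\kappa$ and $M^2=\beta/\kappa$. Hence $\kappa\ge16\gamma$ implies \eqref{S}. Also, $a(\omega_c)<R$ is equivalent to $2\beta(1-M^2)>1+3M^2-2M^4$. For $\gamma<2$ this holds if $\kappa\ge\frac{3\gamma+2}{\gamma(2-\gamma)}$. Thus $\kappa\ge5$ suffices for $\gamma=1$, and $\kappa\ge7.4$ for $\gamma=1.4$.
\end{remark}

\subsection{Discussion and open problems}

In one dimension, Barker, Melinand and Zumbrun \cite{BMZ} found nonuniqueness and Hopf bifurcation numerically, for full gas dynamics with an artificial equation of state. The small-viscosity structure of 1D solutions is studied in \cite{MZ2}, where the multi-D problem is raised again. In several dimensions, steady solutions are locally unique for small data \cite{KK}, and weak shocks far from an outflow boundary of a half-space are stable \cite{KKL}. Zumbrun \cite{Z} gave stability conditions for half-space layers close to a standing shock. Transverse bifurcation of viscous shocks in infinite channels is obtained in \cite{Mo,PYZ} under spectral hypotheses. Here the required spectral behavior is proved.

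The instability is produced by the shock and the outlet together. Constant flows are stable (Lemma \ref{l:energy}), and the isolated inviscid shock is uniformly stable \cite{Ma}. However, a corrugated shock sheds vorticity, which the flow carries to $x=1$. There the condition $u=u_1$ converts it into sound, which travels back and corrugates the shock again. This is the vortical-acoustic cycle that Foglizzo \cite{F1,F2} identified in inviscid accretion flows, where the conversion is caused by gradients due to an external potential. Our relation \eqref{H} has the same two-cycle form as his.

The main analytical step is Proposition \ref{p:evans}, which justifies this relation for \eqref{NS} up to the frequencies at which viscous damping sets in. It is a finite-channel counterpart of the low-frequency expansion of Zumbrun and Serre \cite{ZS}, and it needs no information on the stability of the viscous shock itself. Nonlinear instability follows the method of Grenier \cite{G}. For the bifurcation we combine von Mises coordinates with the equivariant index of \cite{CMY,I}, so that no simplicity or nonresonance condition has to be checked.

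Several questions remain. We do not claim that \eqref{S} is necessary, and we do not know whether the bifurcating solutions are stable. The nonplanar steady solutions of Theorem \ref{t:bif}(i) have nonzero tangential data, so steady uniqueness for purely normal data is left open. So is the case of no-slip side walls.

\subsection*{Notation}
We fix $P,\rho_0,u_0,\mu,W$, and positive constants $c,C$ may depend on them. The norm of $L^2(0,1)$ is $|\cdot|_2$, and $\xi_n=2\pi n/W$.

\section{Planar steady states}\label{s:steady}

For $u_1\le u_0$, the steady state of \cite[Proposition 2.1]{MZ} is given by
\begin{equation}\label{profile}
\hat\rho=M/\hat u,\qquad \nu\hat u_x=g(\hat u)-g(u_0)-\eta,\qquad \hat u(0)=u_0,
\end{equation}
where $\eta\ge0$ is determined by $\hat u(1)=u_1$. The solution of \eqref{profile} is analytic in $(\nu,\eta)$, and the variational equation gives $\partial_\eta\hat u(1)<0$. So either $\eta$ or $u_1$ can serve as an analytic parameter. We write $\hat c^2=P'(\hat\rho)$, so that $g'(\hat u)=M-\hat c^2\hat\rho/\hat u$.

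Let $u_*\in(u_+,u_0)$ be the minimum point of $g$. When $u_1<u_*$, define $x_*$ by $\hat u(x_*)=u_*$, and set
\[
L=1-x_*,\qquad \ell=\frac L\nu,\qquad \ell_-=\frac{x_*}\nu,\qquad z=\frac{x-x_*}\nu\in[-\ell_-,\ell],\qquad \chi(z)=-\hat u_z>0 .
\]
Thus $L$ is the length of the subsonic region, and $\chi(-\ell_-)=\eta$.

\begin{lemma}\label{l:profile}
(i) There are $\theta,C>0$ such that, whenever $0<\eta\le1$ and $u_1<u_*$,
\begin{gather*}
\chi(z)\le Ce^{-\theta|z-z'|}\chi(z')\ \text{ for $z'$ between $0$ and $z$},\qquad C^{-1}e^{-C|z|}\le\chi(z)\le Ce^{-\theta|z|},\\
|\hat u-u_0|\le C\chi\ \text{ for }z\le0,\qquad |\hat u-u_+|\le C(\eta+\chi)\ \text{ for }z\ge0.
\end{gather*}
(ii) As $\delta\to0$, we have $\ell\to\infty$ and $\eta\sqrt\ell\to0$, uniformly for
\begin{equation}\label{window}
0<\nu\le\delta,\qquad u_+-\delta\sqrt\nu\le u_1\le u_++\delta.
\end{equation}
(iii) For fixed $\nu$, one can use $L\in(0,1)$ as a parameter in place of $\eta$. For $L\in[\frac14,\frac34]$ and small $\nu$, one has $\eta+|u_1-u_+|\le e^{-c/\nu}$.
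\end{lemma}

\begin{proof}
(i) The profile stays in the compact set $\{g\le g(u_0)+1\}$. We have $\chi=\eta+g(u_0)-g(\hat u)$ and $\chi_z=g'(\hat u)\chi$, and $\chi(0)$ is bounded above and below. This gives the lower bound on $\chi$, and hence $|\hat u-u_*|\ge c$ for $|z|\ge1$. So $g'(\hat u)$, which has the sign of $-z$, has modulus at least some $\theta>0$ for $|z|\ge1$. The upper bounds on $\chi$ follow, and integration gives the bound on $\hat u-u_0$. For $z\ge0$, convexity gives $c|\hat u-u_+|\le|g(\hat u)-g(u_+)|=|\eta-\chi|$.

(ii) Under \eqref{window}, $\chi\ge\eta-C\delta\sqrt\nu$. The integral of $\chi$ over an interval of length $1/\nu$ is $u_0-u_1$, so $\eta\le C(\delta\sqrt\nu+\nu)$. Since $\ell\le1/\nu$, we get $\eta\sqrt\ell\le C(\delta+\sqrt\nu)$. Moreover
\[
\ell\ge\int_{u_++\delta}^{u_*}\frac{du}{\eta+C(u-u_+)}\longrightarrow\infty.
\]

(iii) The map $\eta\mapsto x_*=\nu\int_{u_*}^{u_0}(\eta+g(u_0)-g(u))^{-1}du$ is a decreasing diffeomorphism of $(0,\infty)$. It satisfies $x_*\le C\nu/\eta$, so $\eta\le1$ for small $\nu$, and (i) applies.
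\end{proof}

\section{Linear estimates}\label{s:linear}

\subsection{The eigenvalue problem}

In this section $u$ denotes a perturbation. Inserting $e^{\lambda t+i\xi y}(r,u,-iw)(x)$, $\xi\in\mathbb R$, in the linearization of \eqref{NS} about $(\hat\rho,\hat u,0)$, and allowing a force $h=(h_1,h_2)$, we obtain
\begin{equation}\label{eig}
\left\{\begin{aligned}
&\lambda r+(\hat ur+\hat\rho u)_x+\xi\hat\rho w=0,\\
&\lambda\hat\rho u+Mu_x+\hat u_x(\hat ur+\hat\rho u)+(\hat c^2r)_x=\nu\big(u_{xx}-\mu\xi^2u+(1-\mu)\xi w_x\big)+h_1,\\
&\lambda\hat\rho w+Mw_x-\xi\hat c^2r=\nu\big(\mu w_{xx}-\xi^2w-(1-\mu)\xi u_x\big)+h_2.
\end{aligned}\right.
\end{equation}
With $V=(u,w)$, the boundary conditions are
\begin{equation}\label{eigBC}
r(0)=0,\quad V(0)=0,\qquad V(1)=0.
\end{equation}
For $h=0$, solutions satisfying the conditions at $x=0$ are parametrized by $V_x(0)\in\mathbb C^2$. The \emph{Evans function} $\D(\lambda,\xi)$ is the determinant of the map $V_x(0)\mapsto V(1)$. It is entire in $\lambda$, real for real $\lambda$, and analytic in $(\nu,\eta)$. Its zeros are the eigenvalues at wave number $\xi$. Where it does not vanish, the boundary value problem is uniquely solvable for arbitrary sources in all three equations.

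We begin with a weighted estimate of Goodman type, in the spirit of \cite{MZ}.

\begin{lemma}\label{l:energy}
If $\Re\lambda\ge0$, solutions of \eqref{eig}-\eqref{eigBC} satisfy
\begin{equation}\label{energy}
|r|_2^2+|V_x|_2^2+(\xi^2+|\lambda|)|V|_2^2\le C|V|_2(|V|_2+|h|_2),
\end{equation}
with $C$ locally uniform in $\nu>0$, $\eta\ge0$. In particular, zeros of $\D$ with $\Re\lambda\ge0$ satisfy $\xi^2+|\lambda|\le C$. There are no such zeros if $\eta=0$, nor if $u_1$ is fixed and $\nu$ is large.
\end{lemma}

\begin{proof}
Let $\phi=e^{-Ax}$ and $d=u_x+\xi w$. Multiply the equations by $\phi\hat c^2\bar r/\hat\rho$, $\phi\bar u$ and $\phi\bar w$, integrate by parts, and add the real parts. The terms $\phi\hat c^2\Re(\bar rd)$ cancel, and the boundary term $|r(1)|^2$ has a favorable sign. What remains is
\[
\int_0^1\phi\Big[(cA-C)|r|^2+\nu\mu(|V_x|^2+\xi^2|V|^2)+\nu(1-\mu)|d|^2\Big]
\le C_A\int_0^1|V|\big(|r|+|V_x|+(1+|\xi|)|V|+|h|\big).
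\]
Fixing $A$ large and using Young's inequality gives \eqref{energy} without the term in $|\lambda|$. That term is recovered by testing the momentum equations with $\bar V$ and taking the modulus.

If $\eta=0$ and $h=0$, the coefficients are constant, and the same computation with $A=0$ gives $V_x=0$. Hence $V=0$ and $r=0$. If $u_1$ is fixed and $\nu\ge1$, then $\hat u_x$ is uniformly bounded, since its mean is $u_1-u_0$ and its oscillation is $O(1/\nu)$. The first equation gives $|r|_2\le C(|V_x|_2+|\xi||V|_2)$. Testing the other two with $\bar V$ then gives $(\nu\mu-C)(|V_x|_2^2+\xi^2|V|_2^2)\le0$.
\end{proof}

\begin{lemma}\label{l:isolated}
Fix $\xi$. Let either $\eta\in[0,\infty)$ vary with $\nu$ fixed, or $\nu\in(0,\infty)$ vary with $u_1$ fixed. The parameter values for which $\D(\cdot,\xi)$ has a zero on $i\mathbb R$ form a locally finite set.
\end{lemma}

\begin{proof}
These values belong to the set $Z$ of parameters for which $\D(\lambda,\xi)=\D(-\lambda,\xi)=0$ for some $\lambda\in\mathbb C$. By Lemma \ref{l:energy}, such $\lambda$ are locally uniformly bounded. Near a given parameter, enclose them in a circle free of zeros, and let $\lambda_1,\dots,\lambda_j$ be all the zeros inside it, with multiplicity. Locally, $Z$ is the zero set of $\prod_{l,m}(\lambda_l+\lambda_m)$. This product is symmetric in the zeros, and so is analytic in the parameter. The set of accumulation points of $Z$ is therefore open and closed. It is not the whole interval, by the last statement of Lemma \ref{l:energy}, so it is empty.
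\end{proof}

\subsection{The inviscid problem}

Put $\lambda=\sigma\xi$. In the variable $T=\xi(x-x_*)$, the linearized Euler equations behind the shock are
\begin{equation}\label{euler}
(\sigma+M\partial_T)r+u_T+w=0,\qquad(\sigma+M\partial_T)u+r_T=0,\qquad(\sigma+M\partial_T)w=r.
\end{equation}
In terms of the fluxes $f=(Mr+u,\,(1+M^2)r+2Mu,\,Mw)$, we write them as $f_T=G(\sigma)f$. From now on $\sigma=i\omega$, with $\omega$ in a complex neighborhood of $(\omega_c,\infty)$, to which $k,a,b$ extend holomorphically. Define
\begin{equation}\label{H}
H(\omega,X)=a(\omega)\cos(k(\omega)X)+i\,b(\omega)\sin(k(\omega)X)+R\,e^{-i\omega X/M}.
\end{equation}

\begin{lemma}\label{l:euler}
The eigenvalues of $G(\sigma)$ are $-i\omega/M$ and $i(M\omega\pm k)/(1-M^2)$. The solution of \eqref{euler} with $f(0)=(-\sigma,0,\beta)$ satisfies
\begin{equation}\label{uE}
u(T)=\frac{\sigma e^{M\sigma X}}{(1-M^2)(\sigma^2-M^2)}\,H(\omega,X),\qquad X=\frac T{1-M^2}.
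\end{equation}
\end{lemma}

\begin{proof}
Let $s=ik$, so that $s^2=\sigma^2+1-M^2$. The general solution is the sum of a sound wave and a vorticity wave:
\begin{gather*}
(r,u,w)=(-\sigma\varphi-M\varphi_T,\ \varphi_T,\ -\varphi)+A_3e^{-\sigma T/M}(0,1,\sigma/M),\\
\varphi=e^{M\sigma X}\big(A_1\cosh sX+A_2s^{-1}\sinh sX\big).
\end{gather*}
This gives the eigenvalues, and
\[
f(0)=(A_2+A_3,\ MA_2-\sigma A_1+2MA_3,\ \sigma A_3-MA_1).
\]
Take $A_1=M(\sigma^2-\beta)/\sigma$, $A_2=\sigma^2+\beta-2M^2$ and $A_3=M^2-\beta$. Then $f(0)=\frac{M^2-\sigma^2}\sigma(-\sigma,0,\beta)$, and
\[
(1-M^2)e^{-M\sigma X}u=(M\sigma A_1+A_2)\cosh sX+\Big(sA_1+\frac{M\sigma}sA_2\Big)\sinh sX-Re^{-\sigma X/M}.
\]
The first two coefficients on the right are $-a$ and $-b$, so the right side is $-H$.
\end{proof}

\subsection{The Evans function at small viscosity}

For $u_1<u_*$ and $\xi>0$, set
\[
K=\nu\xi,\qquad X=\frac{\xi L}{1-M^2}=\frac{K\ell}{1-M^2},\qquad \eps=K^2\ell+\frac\eta K .
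\]
The first term of $\eps$ measures viscous damping between the shock and the outlet. The second measures the influence of the inlet on the shock.

\begin{prop}\label{p:evans}
Let $I\subset(\omega_c,\infty)$ be a compact interval and let $B>0$. There are $X_0,\eps_0>0$ such that, for $X\ge X_0$, $\eps\le\eps_0$, $\Re\omega\in I$ and $|\Im\omega|\le B/X$,
\[
\D(i\omega\xi,\xi)=\D_*\cdot\big(H(\omega,X)+o(1)\big).
\]
Here $o(1)\to0$ as $\eps\to0$, uniformly in the other parameters. The factor $\D_*$ does not vanish, is holomorphic in $\omega$, and is continuous in all parameters.
\end{prop}

\begin{proof}
For real $\omega\in I$, the eigenvalues of $G(\sigma)$ are imaginary and distinct, because $0<k<\omega$. For $X_0$ large, $G=G(\sigma)$ is thus uniformly diagonalizable, with eigenvalues of real part $O(1/X)$. Hence
\begin{equation}\label{prop}
|e^{TG}|\le C\quad\text{for }0\le T\le K\ell,
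\end{equation}
and the prefactor in \eqref{uE} is bounded above and below. We may assume $K\ell\ge1$. Then $K\le\eps$ and $\eta\le\eps K$, and $\ell,\ell_-\to\infty$ as $\eps\to0$. We also take $\theta\le M/\mu$ in Lemma \ref{l:profile}. In this proof all functions are functions of $z$, and $'=d/dz$.

\medskip
\emph{Step 1: flux variables.} Define $f=(f_0,f_1,f_2)$ by
\[
f_0=\hat ur+\hat\rho u,\quad f_1=\hat uf_0+Mu+\hat c^2r-u'-(1-\mu)Kw,\quad f_2=Mw-\mu w'+(1-\mu)Ku.
\]
For $h=0$, system \eqref{eig} becomes
\begin{equation}\label{flux}
\begin{aligned}
f_0'&=-K(\sigma r+\hat\rho w), & u'&=g'(\hat u)u+(\hat u+\hat c^2/\hat u)f_0-f_1-(1-\mu)Kw,\\
f_1'&=-K(\sigma f_0+Mw)-\mu K^2u,\quad & \mu w'&=Mw-f_2+(1-\mu)Ku,\\
f_2'&=K(\hat c^2r-\sigma\hat\rho w)-K^2w, & r&=(f_0-\hat\rho u)/\hat u.
\end{aligned}
\end{equation}
Consider any solution that satisfies all the boundary conditions except possibly $u(\ell)=0$:
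\begin{equation}\label{partialBC}
f_0=u=w=0\ \text{ at }z=-\ell_-,\qquad w(\ell)=0.
\end{equation}
We split off a translation of the shock by writing
\[
u=\alpha\hat u'/K+\tilde u,\qquad r=\alpha\hat\rho'/K+\tilde r,
\]
with $\alpha\in\mathbb C$ fixed by $\tilde u(0)=0$. Then $\tilde r=(f_0-\hat\rho\tilde u)/\hat u$. Let $q=(\tilde u,w)$. Since $\hat u''=g'(\hat u)\hat u'$,
\begin{align}
f'&=\alpha J'+K(Ff+Nq)+O(K^2|q|+K|\alpha|\chi),\label{feq}\\
q'&=\Lambda q+\Gamma f+O(K|q|+|\alpha|\chi),\label{qeq}
\end{align}
where
\begin{gather*}
J=\big(-\sigma(\hat\rho-\rho_0),\,0,\,P(\hat\rho)-P(\rho_0)\big),\qquad
Ff+Nq=(-\sigma\tilde r-\hat\rho w,\,-\sigma f_0-Mw,\,\hat c^2\tilde r-\sigma\hat\rho w),\\
\Lambda=\diag(g'(\hat u),M/\mu),\qquad \Gamma f=\big((\hat u+\hat c^2/\hat u)f_0-f_1,\,-f_2/\mu\big).
\end{gather*}
The matrices $F,N,\Lambda,\Gamma$ are smooth functions of $\hat u$, and a subscript $+$ denotes their values at $u_+$. The relation $q=-\Lambda_+^{-1}\Gamma_+f$ says exactly that $f$ is the vector of Euler fluxes. Consequently
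\begin{equation}\label{G}
G=F_+-N_+\Lambda_+^{-1}\Gamma_+ .
\end{equation}

\emph{Step 2: the supersonic region.} Let $m_-=|\alpha|+|w(0)|$. We claim that
\begin{equation}\label{left}
f(0)=\alpha J(0)+o(1)\,m_- .
\end{equation}
Set $\tau=\sqrt K\le\theta/4$ and $\|\cdot\|_-=\sup_{[-\ell_-,0]}e^{-\tau z}|\cdot|$. Let $\tilde f=f-\alpha J$, and let $f^{in}=\tilde f(-\ell_-)=(0,f^{in}_1,f^{in}_2)$. The propagator of $q'=\Lambda q$ is
\[
\Phi(z,z')=\diag\big(\chi(z)/\chi(z'),\,e^{M(z-z')/\mu}\big)=O(e^{-\theta(z'-z)}),\qquad z\le z'\le0.
\]
We have $|J|\le C\chi$ for $z\le0$. Integrating \eqref{qeq} backward from $0$ therefore gives
\begin{equation}\label{duh}
q(z)=-\int_z^0\Phi(z,z')\,\Gamma\tilde f(z')\,dz'+O\big(K\|q\|_-e^{\tau z}+m_-e^{\theta z/2}\big).
\end{equation}
Thus $\|q\|_-\le C(\|\tilde f\|_-+m_-)$. Integrating \eqref{feq} forward, and using $K/\tau=\tau$, we get
\begin{equation}\label{fdiff}
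\|\tilde f-f^{in}\|_-\le C\tau(\|\tilde f\|_-+m_-).
\end{equation}
Now evaluate \eqref{duh} at $z=-\ell_-$, where $q=(\alpha\eta/K,0)$. The contribution of the constant $f^{in}$ to the right side is
\[
\Big(f_1^{in}\int_{-\ell_-}^0\frac{\chi(-\ell_-)}{\chi(z')}\,dz',\ \ \frac{f^{in}_2}\mu\int_0^{\ell_-}e^{-Mt/\mu}dt\Big).
\]
Both integrals are bounded below, since $|\chi'|\le C\chi$ and $\ell_-\ge1$. With \eqref{fdiff}, it follows that
\[
\|f^{in}\|_-=e^{\tau\ell_-}|f^{in}|\le C\Big(\frac\eta Ke^{\tau\ell_-}+e^{-\theta\ell_-/4}\Big)m_-+C\tau(\|\tilde f\|_-+m_-).
\]
Since $e^{\theta\ell_-}\le C/\eta$, we have
\[
\frac\eta Ke^{\tau\ell_-}\le C\Big(\frac\eta K\Big)^{1-\tau/\theta}K^{-\tau/\theta}\le C\sqrt\eps .
\]
Adding \eqref{fdiff} and absorbing, we find $\|\tilde f\|_-=o(1)m_-$. This proves \eqref{left}.

\medskip
\emph{Step 3: the subsonic region.} Let $m_+=|\alpha|+\sup_{[0,\ell]}|f|$. In \eqref{qeq}, integrate the first component forward from $\tilde u(0)=0$ and the second backward from $w(\ell)=0$. Both kernels decay exponentially, so $\sup_{[0,\ell]}|q|\le Cm_+$. In particular $m_-\le Cm_+$.

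On $[0,\ell]$, the coefficients differ from their values at $u_+$ by $O(\eta+\chi)$, and $\eta\le K$. Set $\psi=f-KN_+\Lambda_+^{-1}q$. By \eqref{feq}--\eqref{G},
\[
\psi'=KG\psi+\alpha J'+O\big((K^2+K\chi)m_+\big).
\]
The integral of the error over $[0,\ell]$ is $O(\eps m_+)$. By \eqref{prop}, $|e^{K(z-z')G}-e^{KzG}|\le CKz'$ for $0\le z'\le z\le\ell$, while $|J'(z')|\le Ce^{-\theta z'}$. Duhamel's formula and \eqref{left} thus give
\begin{equation}\label{right}
f(z)=\alpha\,e^{KzG}J(z)+o(1)\,m_+\quad\text{uniformly on }[0,\ell].
\end{equation}
For small $\eps$, this implies $m_+\le C|\alpha|$.

\medskip
\emph{Step 4: conclusion.} By the last bound, a solution of \eqref{flux}-\eqref{partialBC} with $\alpha=0$ is trivial. So the linear map sending $V_x|_{x=0}$ to $(\alpha,w(\ell))$ has a nonzero determinant $\D_1$, which is holomorphic in $\omega$ and continuous in the parameters. The map $(\alpha,w(\ell))\mapsto(u(\ell),w(\ell))$ is triangular. Hence $\D=\D_1\,u(\ell)$, where $u$ belongs to the solution of \eqref{flux}-\eqref{partialBC} with $\alpha=1$.

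For this solution, let $\pi_1$ be the first component of $q+\Lambda_+^{-1}\Gamma_+f$. It is bounded on $[0,\ell]$ and satisfies $\pi_1'=g'(u_+)\pi_1+O(K+\chi)$. As $g'(u_+)<0$, we get $\pi_1(\ell)=o(1)$. Also $\chi(\ell)/K\le C\ell e^{-\theta\ell}=o(1)$, and $J(\ell)=(1-\rho_0)(-\sigma,0,\beta)+o(1)$ by \eqref{Mbeta}. By \eqref{right}, $u(\ell)$ therefore equals $1-\rho_0$ times the quantity \eqref{uE} at $T=K\ell$, up to $o(1)$. Take for $\D_*$ the product of $(1-\rho_0)\D_1$ and the prefactor in \eqref{uE}.
\end{proof}

\section{Spectral instability}\label{s:spec}

Since $\lambda=i\omega\xi$, growth corresponds to $\Im\omega<0$. We first find such zeros of $H$, by tuning the phases of the sound and vorticity waves.

\begin{lemma}\label{l:roots}
Assume \eqref{S}. There are $c_0>0$, a compact interval $I_0\subset(\omega_c,\infty)$ and a closed disc $\mathcal B\subset\{\Re\zeta>0\}$ with the following property. For every large $X$, there are at least $c_0X$ disjoint discs of the form $\{\omega'-i\zeta/X:\zeta\in\mathcal B\}$, with $\omega'\in I_0$, such that $H(\cdot,X)$ has a zero in each disc and $|H|\ge c_0$ on its boundary.
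\end{lemma}

\begin{proof}
The inequality in \eqref{S} holds on an open set, and $dk/d\omega=\omega/k$ is strictly monotone. So we can choose $\omega_0$ in this set such that $Mp$ is irrational, where $p=\omega_0/k(\omega_0)$. With $a,b$ evaluated at $\omega_0$ and $\vartheta\in(\mathbb R/2\pi\mathbb Z)^2$, let
\[
H_\vartheta(\zeta)=a\cos(\vartheta_1-ip\zeta)+ib\sin(\vartheta_1-ip\zeta)+Re^{-i\vartheta_2-\zeta/M}.
\]
If $a<R$, take $\vartheta^*=(0,\pi)$. Otherwise $b<R$, and we take $\vartheta^*=(\frac\pi2,\frac\pi2)$. Then $H_{\vartheta^*}(\zeta)$ equals, respectively,
\[
a\cosh p\zeta+b\sinh p\zeta-Re^{-\zeta/M}\quad\text{or}\quad i\big(b\cosh p\zeta+a\sinh p\zeta-Re^{-\zeta/M}\big).
\]
In both cases the intermediate value theorem gives a zero $\zeta_0>0$. Let $\mathcal B$ be a small disc about $\zeta_0$ with no zero on its boundary.

For real $\omega'$, put $\vartheta(\omega')=X(k(\omega'),\omega'/M)$. Uniformly for $\zeta\in\mathcal B$,
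\[
H(\omega'-i\zeta/X,X)=H_{\vartheta(\omega')}(\zeta)+O(|\omega'-\omega_0|+1/X).
\]
By Rouch\'e's theorem, there is $\varrho>0$ such that the disc associated with $\omega'$ contains a zero, and $|H|$ is bounded below on its boundary, provided that $|\omega'-\omega_0|$, $1/X$ and $\operatorname{dist}(\vartheta(\omega'),\vartheta^*)$ are at most $\varrho$.

The linear flow on the torus with velocity $(p,1/M)$ is minimal. So there is $t_0$ such that every orbit segment of duration $t_0$ comes within $\varrho/2$ of $\vartheta^*$. Choose an interval $I_0$ about $\omega_0$ of length at most $\varrho$, on which $|dk/d\omega-p|\le\varrho/(2t_0)$. Every subinterval of $I_0$ of length $t_0/X$ then contains an admissible $\omega'$. Selecting such subintervals separated by gaps of length $2\operatorname{diam}(\mathcal B)/X$ proves the lemma.
\end{proof}

\begin{thm}\label{t:spec}
Assume \eqref{S}. There are $c,\delta>0$ such that, whenever
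\[
0<\nu\le\delta\qquad\text{and}\qquad u_+-\delta\sqrt\nu\le u_1\le u_++\delta,
\]
the linearization of \eqref{NS}-\eqref{BC} about the planar steady state has at least $c/\nu$ linearly independent eigenfunctions with eigenvalues in $\{\Re\lambda\ge c\}$.
\end{thm}

\begin{proof}
Choose $I$ and $B$ so that Proposition \ref{p:evans} covers the discs of Lemma \ref{l:roots} for large $X$. Fix $\kappa>0$ so small that the proposition applies, with error less than $c_0$, whenever $\eps\le5\kappa^2$. Consider the wave numbers $\xi=\xi_n$ such that
\[
\kappa\le K\sqrt\ell\le2\kappa .
\]
By Lemma \ref{l:profile}(ii), for small $\delta$ they satisfy $\eps\le4\kappa^2+\eta\sqrt\ell/\kappa\le5\kappa^2$, and $X\ge\kappa\sqrt\ell$ is large. By Rouch\'e's theorem, each of them carries at least $c_0\kappa\sqrt\ell$ distinct eigenvalues of the form
\[
\lambda=i\omega'\xi+(1-M^2)\zeta/L,\qquad \omega'\in I_0,\ \zeta\in\mathcal B .
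\]
Their real parts are at least $c/L\ge c$. The admissible $\xi$ fill an interval of length $\kappa/(\nu\sqrt\ell)\ge\kappa/\sqrt\nu$. For small $\delta$, it contains at least $W\kappa/(4\pi\nu\sqrt\ell)$ of the $\xi_n$. The total is at least $c_0W\kappa^2/(4\pi\nu)$.
\end{proof}

\begin{remark}
The range of data contains the interval $[u_+,u_++\delta]$, which does not depend on $\nu$. The functions $e^{\lambda t}(r\cos\xi y,u\cos\xi y,w\sin\xi y)$ also solve the linearized equations, so the theorem holds in a channel with free-slip walls at $y=0$ and $y=W/2$. All the solutions constructed in this paper extend trivially to a third periodic variable.
\end{remark}

\section{Nonlinear instability}\label{s:nonlin}

In this section $\nu$ and $u_1$ are fixed, and constants may depend on them. We write $U=(\rho,\bu)$ and $\hat U=(\hat\rho,\hat u,0)$.

\begin{thm}\label{t:nonlin}
Under the assumptions of Theorem \ref{t:spec}, there are $\alpha,\eps_*>0$ with the following property. For every integer $j$ and every large $T$, there are smooth initial data $U_{ini}$, compatible with \eqref{BC} to order $j$, such that
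\[
\|U_{ini}-\hat U\|_{C^j}\le C_je^{-\alpha T},
\]
while no classical solution of \eqref{NS}-\eqref{BC} with these data satisfies $\|U(t)-\hat U\|_{L^\infty}\le\eps_*$ on all of $[0,T]$.
\end{thm}

\begin{proof}
We translate the time interval to $[-T,0]$.

\medskip
\emph{Step 1: an approximate solution.} By Lemma \ref{l:energy}, there are finitely many unstable pairs $(\lambda,\xi_n)$. Choose one, $(\lambda,\xi)$, for which $\alpha=\Re\lambda>0$ is maximal. Let $e^{i\xi y}U_{10}(x)$ be an eigenfunction with nonzero real part, and let $U_{01}=\overline{U_{10}}$. For $t\le0$ and small $\kappa>0$, set
\[
U^a=\hat U+\sum_{1\le l+m\le N}\kappa^{l+m}e^{(l\lambda+m\bar\lambda)t+i(l-m)\xi y}\,U_{lm}(x).
\]
On expanding \eqref{NS}, we find that for $l+m\ge2$ the coefficient $U_{lm}$ must solve the linearized problem at frequency $(l\lambda+m\bar\lambda,(l-m)\xi)$, with a smooth source determined by lower-order coefficients. Since $(l+m)\alpha>\alpha$, this problem has a unique solution with homogeneous boundary conditions, and $U_{ml}=\overline{U_{lm}}$. So $U^a$ is real and satisfies \eqref{BC}. It solves the two equations of \eqref{NS} up to residuals $R_0,R_1$ that are $O_N((\kappa e^{\alpha t})^{N+1})$, together with all their derivatives.

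\medskip
\emph{Step 2: compatible data.} Near $x=0$ and $x=1$, system \eqref{NS} can be solved for $\rho_x$ and $\bu_{xx}$. Starting from the traces of $\rho^a,\bu^a,\bu^a_x$, this determines recursively the normal derivatives for which the residuals vanish to any prescribed order at the boundary. They differ from those of $U^a$ by $O(e^{(N+1)\alpha t})$, together with all derivatives in $(t,y)$. Add to $U^a$ the corresponding Taylor polynomials in $x$, cut off away from the boundary, and let $U_{ini}$ be the value of the result at $t=-T$. If the prescribed order is high enough, $U_{ini}$ is compatible to order $j$. Moreover
\[
\|U_{ini}-U^a(-T)\|_{C^j}\le C_{j,N}e^{-(N+1)\alpha T}.
\]

\emph{Step 3: the error.} Let $\eps_1=\frac12\min\hat\rho$, and take $\kappa$ so small that $\|U^a-\hat U\|_{C^1(\{t\le0\}\times\Omega)}\le\eps_1$. Suppose that $U$ is a classical solution with $\|U-\hat U\|_{L^\infty}\le\eps_1$ on $[-T,0]$. Put $s=\ln(\rho/\rho^a)$, $\bw=\bu-\bu^a$ and $D_t=\partial_t+\bu\cdot\nabla$. Then
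\begin{align*}
&D_ts=-\dv\bw-\bw\cdot\nabla\ln\rho^a-R_0/\rho^a,\\
&\rho D_t\bw-\nu\mathcal A\bw+\nabla(P(\rho)-P(\rho^a))=-\rho\bw\cdot\nabla\bu^a-(\rho-\rho^a)(\bu^a_t+\bu^a\cdot\nabla\bu^a)-R_1 .
\end{align*}
Here $\bw=0$ at both ends, $s=0$ at the inlet, and $u>0$ at the outlet. Hence $\mathcal E=\int_\Omega\rho(s^2+|\bw|^2)$ satisfies
\[
\mathcal E'+2\nu\mu\|\nabla\bw\|_{L^2}^2\le C\sqrt{\mathcal E}\,\|\nabla\bw\|_{L^2}+C\mathcal E+C\|(R_0,R_1)\|_{L^2}^2 .
\]
Thus $\mathcal E'\le C_0\mathcal E+C_N(\kappa e^{\alpha t})^{2N+2}$, with $C_0$ independent of $N$ and $\kappa$. Fix $N\ge1$ with $(2N+2)\alpha>C_0$. For $T$ large, depending on $j$ and $\kappa$, Gr\"onwall's inequality gives $\mathcal E(0)\le C_N\kappa^{2N+2}$. Therefore
\[
\|U(0)-\hat U\|_{L^2}\ge c\kappa-C_N\kappa^2\ge c\kappa/2
\]
for a fixed small $\kappa$ that is independent of $j$. Any $\eps_*<\min\{\eps_1,c\kappa/(2\sqrt W)\}$ has the required property.
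\end{proof}

\section{Time-periodic solutions and nonuniqueness}\label{s:bif}

For $\omega\in\mathbb R$, consider steady solutions of \eqref{NS} with the constant data
\begin{equation}\label{BComega}
(\rho,u,v)|_{x=0}=(\rho_0,u_0,\omega),\qquad(u,v)|_{x=1}=(u_1,\omega).
\end{equation}
The planar flow $(\hat\rho,\hat u,\omega)$ is one of them. If $(\rho,u,v)$ is any of them, then by Galilean invariance
\begin{equation}\label{wave}
(\rho,u,v-\omega)(x,y+\omega t)
\end{equation}
solves \eqref{NS}-\eqref{BC}.

We call $p=(\nu,u_1,\omega)$ a \emph{bifurcation point} if there are $p_j\to p$ and classical steady solutions of \eqref{NS}, \eqref{BComega} with parameters $p_j$, which depend nontrivially on $y$ and converge in $C^1\times C^2$ to the planar flow at $p$. Set $d_n(p)=\D(i\omega\xi_n,\xi_n)$.

\begin{prop}\label{p:bif}
Let $\Q$ be a closed topological disc in $\{\nu>0,\ 0<u_1<u_0,\ \omega\in\mathbb R\}$. Suppose that no $d_n$, $n\ge1$, vanishes on $\partial\Q$, and that one of them has nonzero winding number along $\partial\Q$. Then $\Q$ contains a bifurcation point.
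\end{prop}

\begin{proof}
\emph{Step 1: streamline coordinates.} We use a label $\zeta\in\mathbb R/W\mathbb Z$ for the streamlines, in order to avoid a loss of derivatives in the continuity equation. The unknown is a small function $\mathcal V(x,\zeta)\in H^4(\Omega;\mathbb R^2)$ that vanishes at $x=0$. Define
\[
(u,v)=(\hat u,\omega)+\mathcal V,\qquad Y(x,\zeta)=\zeta+\int_0^x\frac vu(x',\zeta)\,dx',\qquad\rho=\frac M{uY_\zeta}.
\]
Then $(x,\zeta)\mapsto(x,y)=(x,Y)$ is a $C^2$ diffeomorphism of $\overline\Omega$. In the variables $(x,y)$ we have $\rho\bu=M(\zeta_y,-\zeta_x)$. So the continuity equation holds identically, and $\rho=\rho_0$ at $x=0$. In the steady momentum equation, substitute
\[
\partial_y\to Y_\zeta^{-1}\partial_\zeta,\qquad\partial_x\to\partial_x-(v/u)Y_\zeta^{-1}\partial_\zeta ,
\]
and write the result as $\mathcal F(\mathcal V,p)=0$. We have $\rho,Y_\zeta\in H^3$, and $H^2(\Omega)$ and $H^3(\Omega)$ are algebras. Hence $\mathcal F$ is a smooth map into $H^2(\Omega;\mathbb R^2)$. It commutes with translations in $\zeta$, and $\mathcal F(0,p)=0$.

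\medskip
\emph{Step 2: the linearization.} The variations of the two vector fields above are multiples of $\partial_\zeta$, which annihilates the planar flow. So $d_{\mathcal V}\mathcal F(0,p)$ is the usual linearized operator, written in the sheared coordinates $y=\hat Y:=\zeta+\omega\int_0^x\hat u^{-1}$. It sends $e^{i\xi_n\hat Y}(u,-iw)(x)$ to $e^{i\xi_n\hat Y}(h_1,-ih_2)(x)$, where \eqref{eig} holds with $\xi=\xi_n$, $\lambda=i\omega\xi_n$ and $r(0)=0$.

By Lemma \ref{l:energy}, there is $N$ such that, for $|n|>N$ and $p\in\Q$, problem \eqref{eig}-\eqref{eigBC} is uniquely solvable, with
\[
|\xi|\,|(r,\xi V,V_x)|_2\le C|h|_2 .
\]
The vector $(r,\xi V,V_x)$ solves a first-order system in $x$, whose coefficients and their derivatives are $O(|\xi|)$, and whose source is $h$ up to constant factors. Differentiating this system gives
\[
\sum_{j\le4}|\xi|^{4-j}|\partial_x^jV|_2\le C\sum_{j\le2}|\xi|^{2-j}|\partial_x^jh|_2 .
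\]
Multiplication by $e^{i\xi\omega\int_0^x\hat u^{-1}}$ changes these weighted norms by bounded factors. So the Dirichlet problem on the modes $|n|>N$ has an inverse bounded from $H^2$ to $H^4$.

For $n=0$ the Dirichlet problem is also invertible. Indeed, \eqref{flux} with $K=0$ gives $f_0=0$ and $f_1,f_2$ constant. The scalar equations for $u$ and $w$, with both end values zero, then force $f_1=f_2=0$.

\medskip
\emph{Step 3: reduction by shooting.} Write $\mathcal V=\sum\mathcal V_n(x)e^{i\xi_n\zeta}$. Let $\mathcal X$ be the space of $\mathcal V\in H^4(\Omega;\mathbb R^2)$ that vanish at $x=0$ and have $\mathcal V_n(1)=0$ for $n=0$ and for $|n|>N$. Consider the map
\[
\mathcal X\ni\mathcal V\longmapsto\big(\mathcal F(\mathcal V,p),\,(\partial_x\mathcal V_n(0))_{1\le n\le N}\big)\in H^2\times(\mathbb C^2)^N .
\]
Its derivative at $0$ is an isomorphism for every $p\in\Q$. This follows from Step 2, since for $1\le|n|\le N$ one now solves an initial value problem. By the inverse function theorem, for small $A\in(\mathbb C^2)^N$ there is a unique small $\mathcal V(A,p)\in\mathcal X$ with $\mathcal F=0$ and $\partial_x\mathcal V_n(0)=A_n$, uniformly in $p\in\Q$. The remaining boundary conditions are
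\[
\mathcal G(A,p):=(\mathcal V_n(1))_{1\le n\le N}=0 .
\]
By uniqueness, $\mathcal G$ commutes with the circle action $A_n\mapsto e^{int}A_n$. Moreover
\[
\mathcal G_n(A,p)=E_n(p)A_n+O(|A|^2),\qquad\det E_n(p)=e^{2i\xi_n\omega\int_0^1\hat u^{-1}}\,d_n(p).
\]
In particular, $\det E_n$ and $d_n$ have the same winding number $w_n$ along $\partial\Q$.

\medskip
\emph{Step 4: the index.} Let $n_*$ be the largest $n$ with $w_n\ne0$; it satisfies $n_*\le N$. Restrict $\mathcal G$ to the subspace where $A_n=0$ unless $n_*$ divides $n$. This subspace is preserved, because it is the fixed space of $t=2\pi/n_*$. Let $\mathbb S$ be a small sphere about $0$ in it.

On $\partial\Q\times\mathbb S$, the map $\mathcal G$ is homotopic to its linear part through nonvanishing equivariant maps. Each loop $E_n$ is homotopic in $GL_2(\mathbb C)$ to $t\mapsto\diag(e^{iw_nt},1)$. If $\mathcal G$ had no zero on $\Q\times\mathbb S$, Lemma \ref{l:index} would give $w_{n_*}/n_*=0$, which is false. So there are zeros $(A^j,p_j)$ with $0\ne A^j\to0$. They give solutions that depend on $\zeta$, and hence on $y$. Any limit point of $(p_j)$ is a bifurcation point.
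\end{proof}

We can now prove the second main result.

\begin{thm}\label{t:bif}
Assume \eqref{S}.

(i) For every sufficiently small $\nu$, there is a bifurcation point $(\nu,u_1,\omega)$ with $|u_1-u_+|\le e^{-c/\nu}$ and $\omega>\omega_c$. The bifurcating solutions have the same viscosity $\nu$. Consequently, for every small $\nu$:
\begin{itemize}
\item there are constant data \eqref{BC} for which \eqref{NS} has a classical time-periodic solution that is neither steady nor planar;
\item there are constant data \eqref{BComega} for which \eqref{NS} has more than one classical steady solution.
\end{itemize}

(ii) Let $\delta$ be as in Theorem \ref{t:spec}. For every fixed $u_1\in[u_+,u_++\delta]$, there are bifurcation points $(\nu_j,u_1,\omega_j)$ with $\nu_j\to0$.
\end{thm}

\begin{proof}
(i) First, there is $\omega_1>\omega_c$ such that $R$ lies strictly between $a(\omega_1)$ and $b(\omega_1)$. Indeed, $a$ is strictly increasing, and $b\to\infty$ as $\omega\downarrow\omega_c$. If $a(\omega_c)<R$, take $\omega_1$ near $\omega_c$. Otherwise $a>R$ on $(\omega_c,\infty)$, and we take the point given by \eqref{S}.

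The ellipse with semi-axes $a(\omega_1),b(\omega_1)$ then crosses the circle of radius $R$ transversally. So the map
\[
\Theta(\vartheta)=a(\omega_1)\cos\vartheta_1+ib(\omega_1)\sin\vartheta_1+Re^{-i\vartheta_2}
\]
has a nondegenerate zero $\vartheta^*\in\mathbb R^2$. Choose $\varrho>0$ so that it is the only zero in $|\vartheta-\vartheta^*|\le2\varrho$.

The map $\Psi(\omega,L)=\frac L{1-M^2}(k(\omega),\omega/M)$ has Jacobian $L/(M(1-M^2)k)\ne0$. It is thus a diffeomorphism near $(\omega_1,\frac12)$. Let $\vartheta^n$ be a point of $\vartheta^*+2\pi\mathbb Z^2$ nearest to $\xi_n\Psi(\omega_1,\frac12)$. For large $n$ and $\varrho\le t\le2\varrho$, the sets
\[
\Q_t=\big\{(\omega,L)\text{ near }(\omega_1,\tfrac12):\ |\xi_n\Psi(\omega,L)-\vartheta^n|\le t\big\}
\]
are closed discs within $O(1/n)$ of $(\omega_1,\frac12)$. On them,
\[
H\Big(\omega,\frac{\xi_nL}{1-M^2}\Big)=\Theta\big(\xi_n\Psi(\omega,L)\big)+O(1/n).
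\]
Fix $n$ large. The left side is then bounded away from $0$ on the curves $\partial\Q_t$, with winding number $\pm1$.

Now let $\nu$ be small, and use $L$ as a parameter in place of $u_1$. By Lemma \ref{l:profile}(iii),
\[
\eps=\nu\xi_n^2L+\frac\eta{\nu\xi_n}\longrightarrow0\quad\text{as }\nu\to0,\text{ uniformly on }\Q_{2\varrho}.
\]
By Proposition \ref{p:evans}, $d_n$ has winding number $\pm1$ along each $\partial\Q_t$. For fixed $\nu$, only finitely many $d_m$ vanish somewhere in $\Q_{2\varrho}$, by Lemma \ref{l:energy}. Each of them vanishes for only finitely many $L$, by Lemma \ref{l:isolated}, and so at finitely many points. Choose $t$ so that $\partial\Q_t$ avoids these points, and apply Proposition \ref{p:bif}.

The bound on $u_1$ comes from Lemma \ref{l:profile}(iii). Each nonplanar solution has the same data \eqref{BComega} as a planar one. Since $\omega>0$, the solution \eqref{wave} is not steady, and it has period $W/\omega$.

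\medskip
(ii) Let $m_n(\nu)$ be the number of zeros of $\D(\cdot,\xi_n)$ in $\Re\lambda>0$, with multiplicity. The sum $\sum_{n\ge1}m_n(\nu)$ is finite by Lemma \ref{l:energy}. It tends to infinity as $\nu\to0$, by the proof of Theorem \ref{t:spec}. By Lemma \ref{l:isolated}, only countably many $\nu$ admit an imaginary zero for some $n$. So there are arbitrarily small $\nu'<\nu''$ outside this countable set, and $n\ge1$, with $m_n(\nu')\ne m_n(\nu'')$.

Take $\Q=[\nu',\nu'']\times\{u_1\}\times[-B,B]$, with $B$ large. By Lemma \ref{l:energy}, for $\nu\in[\nu',\nu'']$ there are no zeros with $\Re\lambda\ge0$ and $|\lambda|\ge B\xi_1$. So no $d_m$, $m\ge1$, vanishes on $\partial\Q$. Apply the argument principle to the half-disc $\{\Re\lambda\ge0,\ |\lambda|\le B\xi_n\}$ at $\nu'$ and at $\nu''$. Its curved boundary stays free of zeros for all intermediate $\nu$. Hence the winding number of $d_n$ along $\partial\Q$ is $\pm(m_n(\nu')-m_n(\nu''))\ne0$, and Proposition \ref{p:bif} applies.
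\end{proof}

\appendix
\section{An equivariant index}

The following obstruction is classical in equivariant bifurcation theory; see \cite{CMY,I}. We include a proof. Let the circle act on $\mathbb C^d$ by $A_j\mapsto e^{in_jt}A_j$, with positive integers $n_j$. Let $\mathbb S$ be the unit sphere of $\mathbb C^d$, and $\mathbb D$ the closed unit disc of $\mathbb C$.

\begin{lemma}\label{l:index}
Let $w_1,\dots,w_d\in\mathbb Z$. If the map $(e^{it},A)\mapsto(e^{iw_jt}A_j)_j$ extends from $\partial\mathbb D\times\mathbb S$ to a continuous equivariant map $\mathcal G:\mathbb D\times\mathbb S\to\mathbb C^d\setminus\{0\}$, then $\sum_jw_j/n_j=0$.
\end{lemma}

\begin{proof}
After smoothing, averaging over the circle and normalizing, we may assume that $\mathcal G$ is smooth with values in $\mathbb S$, with the same boundary values. Let $Z$ be the generator of the action, which vanishes nowhere. Define the invariant $1$-forms
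\[
\phi=\sum_jn_j^{-1}\Im(\bar A_j\,dA_j),\qquad\psi=\mathcal G^*\phi .
\]
Both take the value $1$ on $Z$, so $\iota_Zd\phi=\iota_Zd\psi=0$. Also $(d\phi)^d=(d\psi)^d=0$, because $\dim\mathbb S=2d-1$. Let
\[
\Xi=\phi\wedge\psi\wedge\sum_{j=0}^{d-1}(d\phi)^j\wedge(d\psi)^{d-1-j}.
\]
Then $d\Xi=(\psi-\phi)\wedge\sum_{j=1}^{d-1}(d\phi)^j\wedge(d\psi)^{d-j}$. This is a form of top degree annihilated by $\iota_Z$, so it is zero. By Stokes' theorem, $\int_{\partial\mathbb D\times\mathbb S}\Xi=0$.

On the boundary, $\psi=\phi+h\,dt$ with $h=\sum_jw_j|A_j|^2/n_j$. So $\Xi$ is a nonzero constant times $h\,dt\wedge\phi\wedge(d\phi)^{d-1}$. In polar coordinates, every term of $\phi\wedge(d\phi)^{d-1}$ contains each $d\arg A_j$ exactly once. This form is therefore $(n_1\cdots n_d)^{-1}$ times its value for unit weights, which is a nonzero multiple of the volume form of $\mathbb S$. Hence $h$ has mean zero on $\mathbb S$. Its mean is $d^{-1}\sum_jw_j/n_j$.
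\end{proof}

\small
\begin{thebibliography}{BMZ}
\bibitem[BMZ]{BMZ} B. Barker, B. Melinand and K. Zumbrun, Existence and stability of steady noncharacteristic solutions on a finite interval of full compressible Navier-Stokes equations, arXiv:1911.06691.
\bibitem[CMY]{CMY} S.-N. Chow, J. Mallet-Paret and J. A. Yorke, Global Hopf bifurcation from a multiple eigenvalue, \emph{Nonlinear Anal.} 2 (1978).
\bibitem[F1]{F1} T. Foglizzo, Non-radial instabilities of isothermal Bondi accretion with a shock: vortical-acoustic cycle vs.\ post-shock acceleration, \emph{Astron. Astrophys.} 392 (2002).
\bibitem[F2]{F2} T. Foglizzo, A simple toy model of the advective-acoustic instability I. Perturbative approach, arXiv:0809.2302.
\bibitem[G]{G} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem[I]{I} J. Ize, Obstruction theory and multiparameter Hopf bifurcation, \emph{Trans. Amer. Math. Soc.} 289 (1985).
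\bibitem[KK]{KK} J. R. Kweon and R. B. Kellogg, Compressible Navier-Stokes equations in a bounded domain with inflow boundary condition, \emph{SIAM J. Math. Anal.} 28 (1997).
\bibitem[KKL]{KKL} M.-J. Kang, H. Kim and H. Lee, Asymptotic stability of viscous shock for the outflow problem of 3D Navier-Stokes system, arXiv:2609.07071.
\bibitem[Ma]{Ma} A. Majda, The stability of multidimensional shock fronts, \emph{Mem. Amer. Math. Soc.} 275 (1983).
\bibitem[Mo]{Mo} R. A. Monteiro, Transverse steady bifurcation of viscous shock solutions of a hyperbolic-parabolic model in a strip, arXiv:1312.5762.
\bibitem[MZ1]{MZ} B. Melinand and K. Zumbrun, Existence and stability of steady compressible Navier-Stokes solutions on a finite interval with noncharacteristic boundary conditions, arXiv:1710.10674.
\bibitem[MZ2]{MZ2} B. Melinand and K. Zumbrun, Existence and behavior of steady solutions on an interval for general hyperbolic-parabolic systems of conservation laws, arXiv:2112.03995.
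\bibitem[PYZ]{PYZ} A. Pogan, J. Yao and K. Zumbrun, O(2) Hopf bifurcation of viscous shock waves in a channel, arXiv:1401.2197.
\bibitem[Z]{Z} K. Zumbrun, Stability of noncharacteristic boundary layers in the standing shock limit, arXiv:0809.2584.
\bibitem[ZS]{ZS} K. Zumbrun and D. Serre, Viscous and inviscid stability of multidimensional planar shock fronts, \emph{Indiana Univ. Math. J.} 48 (1999).
\end{thebibliography}

\end{document}
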